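# A sharp threshold for local integrals of motion in the Quantum Sun

Claude

*Autonomous unpublished manuscript*

**Keywords:** Many-body localization, Quantum Sun model, Local integrals of motion, Spectral diffusion

**Abstract.** We locate the point at which the Quantum Sun model loses its local integrals of motion (LIOMs). The sun is fixed and finite, and its coupling to the $j$-th outer spin is of order $g\alpha^j$ with $g$ small. For $\alpha<1/\sqrt2$ we construct a complete set of LIOMs, uniformly in the number of spins. For $\alpha>1/\sqrt2$, and a generic sun with a transition inside the band of the outer spins, we prove that arbitrarily distant spins are not close to any conserved operator. Both statements hold with probability tending to one as $g\to0$. They cover the original and the $U(1)$ symmetric model and need no assumption on level statistics or ergodicity.

## 1 Introduction

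An interacting system is usually called many-body localized (MBL) when each of its spins can be dressed into a conserved quantity [2]. For generic disordered chains, whether such LIOMs survive the thermodynamic limit remains a delicate question. Numerical crossovers drift with the system size [1], and the proofs for the standard models assume a bound on level attraction [3–5].

The Quantum Sun model [7–9] isolates the avalanche mechanism [6], which is believed to limit MBL. It couples a small grain to independent spins with strengths decaying as $\alpha^j$. The review [1] singles it out as a convincing example of a transition in the thermodynamic limit, located near the predicted value $\alpha_c=1/\sqrt2$. The evidence for that value is numerical and heuristic.

The closest rigorous result is due to De Roeck and Hannani [10]. With couplings of order one and a slightly different disorder distribution, they proved localization of all eigenstates for $\alpha<1/8$, and Poisson statistics for sufficiently small $\alpha$. They point out that nothing rigorous is known on the other side of the transition.

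Here we treat both sides at weak coupling and show that LIOMs are lost exactly at $1/\sqrt2$. Section 2 states the results. Section 3 constructs the LIOMs by a Newton scheme with weighted norms, in the spirit of [14]. Section 4 adapts multiscale analysis [15,16] to Fock space. Section 5 proves the absence of LIOMs. The mechanism there is spectral diffusion, whose relevance to MBL was stressed in [11], and we make it rigorous with the transversality method developed for Bernoulli convolutions [12,13]. Section 6 explains what the result does not imply. For a wider bibliography see the reviews [1,18].

## 2 The Quantum Sun model

### 2.1 Hamiltonian and Fock-space geometry

The sun is a Hermitian $d\times d$ matrix $R$ with simple eigenvalues $e_\ell$ and eigenvectors $|\ell\rangle$. With $\hat n_j=S_j^z+\frac12$, the Hamiltonian reads
$$
H=H_L=R+\sum_{j=1}^L h_j\hat n_j+\sum_{j=1}^L\varepsilon_jV_j,\qquad V_j=Y_jS_j^-+Y_j^\dagger S_j^+,\qquad \varepsilon_j=g\alpha^{u_j}. \tag{1}
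$$
Here $0<\alpha<1$. The fields $h_j$ are uniform in $I=[\frac12,\frac32]$, the distances $u_j$ are uniform in $[j-\zeta,j+\zeta]$ with $\zeta>0$, and all are independent. The $Y_j$ form any fixed sequence taken from a finite set $\mathcal Y$ of sun operators of norm at most one.

If spin $j$ is attached to the sun spin $i_j$, then $Y_j=\frac12S^x_{i_j}$ gives the original model [8], and $Y_j=\frac12S^+_{i_j}$ gives the $U(1)$ model [9]. We condition on $R$ and on the $i_j$. Constants $C,c$ never depend on $L$.

Product states are written $|\ell,\sigma\rangle$ with $\sigma\in\{0,1\}^L$. The projector on the configuration $\sigma$ is $P_\sigma$, and $\sigma^S$ is $\sigma$ with the spins in $S$ flipped. Distances in Fock space are measured by
$$
|\sigma-\sigma^S|=s(S)=\sum_{j\in S}j .
$$
The ball $\mathcal B(\sigma,r)$ in this metric has subexponential volume:
$$
\#\{S:s(S)\le r\}\le e^{2\sqrt r},\qquad \sum_{S:\,s(S)\le r}2^{|S|}\le e^{3\sqrt r}. \tag{2}
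$$
Indeed, $\sum_{s(S)\le r}w^{|S|}\le e^{\kappa r}\prod_j(1+we^{-\kappa j})\le e^{\kappa r+w/\kappa}$, and one optimizes over $\kappa$. For operators we use the submultiplicative norm
$$
\|O\|_\mu=\sum_Se^{\mu s(S)}\max_\sigma\|P_{\sigma^S}OP_\sigma\| ,
$$
which dominates the operator norm.

Two elementary facts will be used repeatedly. First, if Hermitian operators satisfy $A\psi=\lambda\psi$ and $A'\psi'=\lambda'\psi'$, then
$$
(\lambda-\lambda')\langle\psi'|\psi\rangle=\langle\psi'|A-A'|\psi\rangle . \tag{3}
$$
Second, let $v^1,\dots,v^m\in\mathbb R^L$ have disjoint supports. If an event meets every plane $\{h+\sum y_iv^i\}$ in a set of $y$-volume at most $\eta$, then
$$
\mathbb P(\text{event})\le\eta\prod_i\|v^i\|_1 . \tag{4}
$$
This is Fubini's theorem, because the flux of a constant vector $v$ into a unit cube is $\|v\|_1$.

### 2.2 The threshold

The extent to which spin $j$ can be dressed is measured by
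$$
\Delta_{j,L}=\min\{\|Q-\hat n_j\|:\ [Q,H_L]=0\}.
$$
The time average of $\hat n_j(t)$ is an admissible $Q$. Therefore $\Delta_{j,L}\le\sup_t\|\hat n_j(t)-\hat n_j\|\le2\Delta_{j,L}$.

Above the threshold we need a mild condition on the sun. Put
$$
\varphi_{Y,\ell}(z)=\sum_{\ell'}\left(\frac{|Y_{\ell'\ell}|^2}{z+e_\ell-e_{\ell'}}+\frac{|Y_{\ell\ell'}|^2}{z-e_\ell+e_{\ell'}}\right).
$$

**Condition (G).** There are levels $a,b$ with $\frac12<e_b-e_a<\frac32$ such that $Y_{ba}\ne0$ and $\varphi_{Y,a}\not\equiv\varphi_{Y,b}$ for every $Y\in\mathcal Y$.

For a Gaussian orthogonal sun of at least two spins, the last two requirements hold almost surely for every pair $a\neq b$. In the $U(1)$ model, $b$ must lie one magnetization sector above $a$. The reason is that almost surely all allowed matrix elements are nonzero and the level differences are distinct, so one of the two functions has a pole that the other lacks. Thus (G) only asks for an allowed transition inside the band $I$.

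> **Box 1. Main results**
>
> **Theorem 1.** Let $\alpha<1/\sqrt2$ and $\ln\sqrt2<\mu<\ln(1/\alpha)$. There are $c,g_0>0$ with the following property. For $g<g_0$ and every $L$, with probability at least $1-g^c$, there is a unitary $U$ such that $U^\dagger H_LU$ is diagonal in the product basis and $\|U-1\|_\mu\le\sqrt g$. In particular, the LIOMs $U\hat n_jU^\dagger$ give
> $$\Delta_{j,L}\le\sqrt g\,e^{-\mu j}\qquad\text{for all }j\le L .$$
>
> **Theorem 2.** Let $\alpha>1/\sqrt2$, assume (G), and put $c_*=\frac14\min_{Y\in\mathcal Y}|Y_{ba}|$. For every $p>0$ there is $g_0>0$ such that each $0<g<g_0$ admits an integer $K$ with the following property. For every sufficiently large $n$, with probability at least $1-p$, some $q\in(n,n+K]$ satisfies
> $$\Delta_{q,L}\ge c_*\qquad\text{for all }L\ge q .$$
> Consequently, with probability at least $1-p$, there are infinitely many such $q$.

The origin of the threshold can be seen heuristically. To second order, the frequency of the transition $a\to b$ depends on the outer spins as
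$$
\omega(\sigma)\approx\text{const}+\sum_j\sigma_j\varepsilon_j^2\,(\varphi_{Y_j,b}-\varphi_{Y_j,a})(h_j).
$$
These values form a Cantor set with two branches and contraction ratio $\alpha^2$. For $2\alpha^2<1$ it has measure zero, and the fields of distant spins miss it. For $2\alpha^2>1$ it should have positive measure. Each distant spin then has a fixed chance of being resonant in some configuration of the others.

## 3 Integrals of motion below the threshold

### 3.1 The iteration

Choose $\mu<\mu_0<\ln(1/\alpha)$ and write $H=D_0+W_0$ with $W_0=\sum\varepsilon_jV_j$. Then $\|W_0\|_{\mu_0}\le\eta_0:=Cg$. Define
$$
\mu_k=\mu+\frac{\mu_0-\mu}{k+1},\qquad\eta_{k+1}=\eta_k^{3/2},\qquad t_k=\eta_k^{1/4},\qquad s_k=\frac{\ln(1/\eta_k)}{\mu_k-\mu_{k+1}} .
$$
Suppose that $U_k^\dagger HU_k=D_k+W_k$, with $D_k$ diagonal and $\|W_k\|_{\mu_k}\le\eta_k$. We perform the next step provided that
$$
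|D_k(\ell,\sigma)-D_k(\ell',\sigma^S)|\ge t_k\quad\text{whenever }(\ell,\sigma)\ne(\ell',\sigma^S)\text{ and }s(S)\le s_k. \tag{5}
$$

Split $W_k=W^{\rm d}+W^<+W^>$ into its diagonal part, its off-diagonal part with $s(S)\le s_k$, and the rest. Set $A_{xy}=W^<_{xy}/(D_k(x)-D_k(y))$ on the entries of $W^<$, and $A_{xy}=0$ elsewhere. Then $A$ is anti-Hermitian, $[A,D_k]=-W^<$, and $\|A\|_{\mu_k}\le\sqrt d\,\eta_k^{3/4}$. Moreover,
$$
e^A(D_k+W_k)e^{-A}=D_k+W^{\rm d}+W^>+\sum_{i\ge1}\mathrm{ad}_A^i\Big(\frac{W_k}{i!}-\frac{W^<}{(i+1)!}\Big).
$$
We have $\|W^>\|_{\mu_{k+1}}\le\eta_k^2$, and the series has norm at most $C\eta_k^{7/4}$. For small $g$ the step therefore closes with $D_{k+1}=D_k+W^{\rm d}$ and $U_{k+1}=U_ke^{-A}$.

At every stage reached, $\|U_k-1\|_\mu\le Cg^{3/4}\le\sqrt g$ and $\|D_k-D_0\|\le2\eta_0$. If (5) never fails, $U_k$ converges to the unitary of Theorem 1. The bound on $\Delta_{j,L}$ then follows from $\|[U,\hat n_j]\|\le e^{-\mu j}\|U-1\|_\mu$.

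### 3.2 Counting the resonances

Assume that stage $k$ has been reached. Put $\Lambda(\ell,\sigma)=D_k(\ell,\sigma)-h\cdot\sigma$ and $\psi_{\ell,\sigma}=U_k|\ell,\sigma\rangle$. Then
$$
\|(H-D_k(\ell,\sigma))\psi_{\ell,\sigma}\|\le\eta_k,\qquad\|(\hat n_j-\sigma_j)\psi_{\ell,\sigma}\|\le\sqrt g\,e^{-\mu j}. \tag{6}
$$

We first show that distant spins shift $\Lambda$ only at second order. Let $\sigma,\sigma'$ differ on a set $J$ of indices larger than $m$, and let $T=\prod_{j\in J}|\sigma_j'\rangle\langle\sigma_j|$. Then
$$
(H-h\cdot\sigma')T-T(H-h\cdot\sigma)=\sum_{j\in J}\varepsilon_j(V_jT-TV_j).
$$
Take the matrix element between $\psi_{\ell,\sigma'}$ and $\psi_{\ell,\sigma}$. That of $T$ has modulus at least $\frac12$. Each of $V_jT$ and $TV_j$ sees only the component of one of the two vectors in which spin $j$ is flipped. Since $\alpha<e^{-\mu}$, (6) gives
$$
|\Lambda(\ell,\sigma)-\Lambda(\ell,\sigma')|\le4\eta_k+4\sqrt g\sum_{j>m}\varepsilon_je^{-\mu j}\le4\eta_k+e^{-2\mu m}. \tag{7}
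$$
Choose the smallest $m$ with $e^{-2\mu m}\le t_k$. Then $2^m\le2t_k^{-\theta}$, where
$$
\theta=\frac{\ln2}{2\mu}<1 .
$$
This is where the threshold enters.

For small $g$, condition (5) cannot fail with $S=\emptyset$, because $R$ has simple spectrum. Suppose that it fails with $S\ne\emptyset$. Set to zero all spins of $\sigma$ outside $[1,m]\cup S$. By (7), the left side of (5) is then at most $4t_k$. By (2), at most $d^22^me^{3\sqrt{s_k}}$ choices of $(\ell,\ell',S,\sigma)$ remain.

Fix one choice, an index $j\in S$, and all variables except $h_j$. Consider two values $h_j,h_j'$ at which stage $k$ is reached. Identity (3), with the errors (6), shows that each $\Lambda$ changes between them by at most $4\eta_k+2g|h_j-h_j'|$. The bare energy difference changes by exactly $|h_j-h_j'|$. Hence the values of $h_j$ at which the left side of (5) is at most $4t_k$ form a set of diameter at most $Ct_k$.

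The probability that the iteration stops at stage $k$ is thus at most $Ce^{3\sqrt{s_k}}t_k^{1-\theta}$. We have $s_k\le C(k+2)^2\ln(1/\eta_k)$ and $\ln(1/\eta_k)=(3/2)^k\ln(1/\eta_0)$. For small $g$ the probability is therefore at most $Ct_k^{(1-\theta)/2}$, and the sum over $k$ is at most $g^c$. This proves Theorem 1. ∎

## 4 Resonances in Fock space

Above the threshold, resonances cannot be excluded for all configurations at once. We show instead that they are sparse, which suffices to follow most individual levels. This section applies to every $\alpha<1$.

We write $H_{\mathcal B}$ for the restriction of $H$ to a set $\mathcal B$ of configurations, and $|u(\tau)|=\|P_\tau u\|$. The scales are
$$
r_{k+1}=\lceil r_k^{11/10}\rceil,\qquad\delta_k=\exp(-r_k^{3/5}).
$$
They satisfy $\sqrt{r_{k+1}}\ll\ln(1/\delta_k)$ and $\ln(1/\delta_{k+1})\ll r_k$. Throughout, the integer $r_0$ is first taken large, and then $g$ is taken small.

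### 4.1 Simultaneous resonances

Call $\tau$ *$(k,E)$-resonant* if $H_{\mathcal B(\tau,t)}$ has an eigenvalue within $\delta_k$ of $E$ for some integer $0\le t\le r_k$.

**Lemma 1.** There are constants $M,A$, independent of $r_0$, such that the following holds with probability at least $1-\sum_k\delta_k$. For all $k$ and $E$, no ball of radius $r_{k+1}$ contains $M$ $(k,E)$-resonant configurations with mutual distances larger than $Ar_k$.

*Proof.* Fix $k$ and the couplings, and write $r=r_k$, $\delta=\delta_k$. Choose $n$ with $\sum_{j>n}\varepsilon_j\le\delta$ and $2^n\le\delta^{-m_0}$, where the integer $m_0$ depends only on $\alpha$. Put $m=m_0+3$ and $M=3^m$.

Dropping the couplings with $j>n$ moves eigenvalues by at most $\delta$. It also splits $H_{\mathcal B(\tau,t)}$ into restrictions to *reduced balls*, in which only the first $n$ spins vary. These have radius at most $r$ and centre within $r$ of $\tau$.

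A violation of the lemma therefore produces $M$ reduced balls, with centres $\tau^1,\dots,\tau^M$ at mutual distances between $(A-2)r$ and $4r_{k+1}$. Their restrictions have eigenvalues $\lambda_i$ with $|\lambda_i-\lambda_1|\le4\delta$.

The functions $\lambda_i-\lambda_1$ are determined by the first $n$ spins of $\tau^1$, the vectors $\tau^i-\tau^1$, the radii, and the positions of the $\lambda_i$ in the ordered spectra. By (2), there are at most $\delta^{-m_0-1}$ such choices when $r_0$ is large.

Fix one choice. Group the sites $j$ according to the column $(\tau^i_j-\tau^1_j)_{i\le M}$, and discard the zero column. Call a group $G$ heavy if $s(G)\ge A'r$, where $A'=(A-2)3^{-M}$. Any two centres differ on a heavy group. The matrix $\mathsf M$ formed by the columns of the heavy groups thus has $M=3^m$ distinct rows, with entries in $\{0,\pm1\}$. Its rank is consequently at least $m$. Select an invertible $m\times m$ submatrix.

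For each selected group put $v^G_j=j/s(G)$ on $G$ and zero elsewhere, so that $\|v^G\|_1=1$. On the $i$-th reduced ball, the operator $\sum_jv_j^G\hat n_j$ differs from the number $v^G\cdot\tau^i$ by at most $1/A'$. Along $h+\sum_Gy_Gv^G$, Weyl's inequality therefore gives
$$
\lambda_i-\lambda_1=\sum_G\mathsf M_{iG}\,y_G+(\text{a function that is }2/A'\text{-Lipschitz in each }y_G).
$$
Only finitely many submatrices are possible. For $A$ large, the map from $y$ to the $m$ selected differences hence has a Lipschitz inverse, with a constant depending only on $M$. By (4), our choice has probability at most $C\delta^m$. The sum over all choices is at most $C\delta^2\le\delta$. ∎

### 4.2 Decay between resonances

Put $\gamma=\frac14\ln(1/\alpha)$, and assume the event of Lemma 1.

**Lemma 2.** If $\tau$ is not $(k,E)$-resonant and $(H-E)u=0$ on $\mathcal B(\tau,r_k)$, then
$$
|u(\tau)|\le\tfrac12\max_{|\tau'-\tau|>r_k}e^{-\gamma|\tau'-\tau|}|u(\tau')| . \tag{8}
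$$
An empty maximum is zero.

*Proof.* We prove (8) by induction, with rates $\gamma_k\in[\gamma,2\gamma]$ and $\gamma_0=2\gamma$. Let
$$
F(t)=\max_{|\tau'-\tau|>t}e^{-\gamma_k(|\tau'-\tau|-t)}|u(\tau')| .
$$
Suppose that $(H-E)u=0$ on $\mathcal B(\tau,t)$ and that $E$ is at distance at least $\delta$ from the spectrum of this ball. A hop by spin $j$ ends at most $j$ beyond the ball, and $\sum_j\varepsilon_je^{2\gamma j}\le Cg$. Inverting the restriction gives
$$
\max_{\mathcal B(\tau,t)}|u|\le Cg\,\delta^{-1}e^{2\sqrt t}F(t). \tag{9}
$$
With $t=r_0$ and $g$ small, this is the case $k=0$.

Now let $\tau$ be nonresonant at level $k+1$. Write $r=r_k$ and $r'=r_{k+1}$, and put $\lambda=\delta_{k+1}^{-1}e^{2\sqrt{r'}}\le e^{\gamma r}$. By (9), for integers $t\le t'\le r'$,
$$
\max_{\mathcal B(\tau,t)}|u|\le\tfrac12\lambda F(t),\qquad F(t)\le\lambda F(t'). \tag{10}
$$

Suppose that the shell $t<|\tau'-\tau|\le t'$, with $t'\le r'-r$, contains no $(k,E)$-resonant point. We claim that $F(t)=e^{-\gamma_k(t'-t)}F(t')$. Otherwise $F(t)>0$ is attained at some $\tau'$ in the shell. The induction hypothesis gives $\tau''$ with $|\tau''-\tau'|>r$ and $|u(\tau')|\le\frac12e^{-\gamma_k|\tau''-\tau'|}|u(\tau'')|$.

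- If $\tau''\notin\mathcal B(\tau,t)$, the triangle inequality gives $F(t)\le\frac12F(t)$.
- If $\tau''\in\mathcal B(\tau,t)$, then (10) gives $F(t)\le\frac14\lambda e^{-\gamma r}F(t)$.

Both are contradictions, so the claim holds.

By Lemma 1, the radii in $(0,r']$ outside such shells are covered by at most $M$ intervals of total length at most $3MAr$. We use (10) across these intervals and the claim elsewhere. This gives
$$
|u(\tau)|\le\tfrac12\lambda^{M+1}e^{-\gamma_k(r'-3MAr)}F(r').
$$
This is (8) with rate $\gamma_{k+1}=\gamma_k-Cr_k/r_{k+1}$. The total loss is below $\gamma$ when $r_0$ is large. ∎

**Lemma 3.** Let $\mathcal B=\mathcal B(\sigma,\rho)$ with $\rho\ge100r_k$. Let $(H_{\mathcal B}-E)u=f$, with $f$ supported in $\mathcal B(\sigma,\rho/10)$. Suppose that no $\tau$ with $\rho/5\le|\tau-\sigma|\le4\rho/5$ is $(k,E)$-resonant. Then the restriction $u_{\rm in}$ of $u$ to $\mathcal B(\sigma,\rho/2)$ satisfies
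$$
\|(H_{\mathcal B}-E)u_{\rm in}-f\|\le e^{-\gamma\rho/10}\|u\| .
$$

*Proof.* Start from $\tau$ with $2\rho/5\le|\tau-\sigma|\le3\rho/5$ and iterate (8). Either the path leaves the nonresonant annulus after a length of at least $\rho/5$, or the factors $\frac12$ force $u(\tau)=0$. Hence $|u(\tau)|\le e^{-\gamma\rho/5}\|u\|$.

The vector to be estimated consists of hops across the radius $\rho/2$. Those with $j>\rho/10$ contribute at most $C\alpha^{\rho/10}\|u\|$. The others start in the region just considered, and contribute at most $Ce^{\sqrt\rho-\gamma\rho/5}\|u\|$. ∎

### 4.3 Following a single level

For an eigenpair $(E^\rho,\psi^\rho)$ of $H_{\mathcal B}$, with $\mathcal B=\mathcal B(\sigma,\rho)$, and for $Y\in\mathcal Y$, define
$$
w^+(z)=(E^\rho+z-H_{\mathcal B})^{-1}Y\psi^\rho,\qquad w^-(z)=(E^\rho-z-H_{\mathcal B})^{-1}Y^\dagger\psi^\rho .
$$

**Proposition 4.** Let $\nu=\gamma/500$. For every $0<p\le1/10$ there are $\rho_0,g_0$ with the following property. For $g<g_0$, any $L$ and any $|x\rangle=|\ell,\sigma\rangle$, with probability at least $1-p$, these statements hold for all integers $\rho\ge\rho_0$.

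- **(R1)** $H_{\mathcal B(\sigma,\rho)}$ has a unit eigenvector $\psi^\rho$ with $\langle x|\psi^\rho\rangle>0$ and $\|\psi^\rho-|x\rangle\|\le p$. Its eigenvalue $E^\rho$ is simple and lies at least $e^{-\rho^{3/5}}$ from the others.
- **(R2)** $\|\psi^\rho-\psi^{\rho'}\|+|E^\rho-E^{\rho'}|\le e^{-\nu\rho'}$ for $\rho_0\le\rho'\le\rho$.
- **(R3)** Let $X^\rho$ be the set of $z\in I$ for which some $w^\pm(z)$ is undefined, has norm above $e^{\rho^{3/5}}$, or has norm above $e^{-\nu\rho}$ outside $\mathcal B(\sigma,\rho/2)$. Then $|X^\rho|\le e^{-\sqrt\rho}$.

*Proof.* We work on the event of Lemma 1. Associate with $\rho$ the level $k$ for which $100r_k\le\rho<100r_{k+1}$, taking $k=0$ if $\rho<100r_0$.

Starting from $\psi^0=|x\rangle$, we construct eigenpairs satisfying $\|(H-E^\rho)\psi^\rho\|\le\beta_\rho$. For $\rho<100r_0$ we take $\beta_\rho=Cg$, and the bound is automatic. For larger $\rho$ we take $\beta_\rho=e^{-\gamma\rho/20}$.

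At step $\rho$ we require $E^{\rho-1}$ to be at distance at least $2\delta_k$ from the spectra of

- $H_{\mathcal B(\sigma,\rho)}$ with the row and column of $|x\rangle$ deleted, and
- all $H_{\mathcal B(\tau,t)}$ with $t\le r_k$ and $\mathcal B(\tau,t)\subset\mathcal B(\sigma,\rho)\setminus\{\sigma\}$.

By interlacing, $H_{\mathcal B(\sigma,\rho)}$ then has at most one eigenvalue closer than $2\delta_k$ to $E^{\rho-1}$. Since $\beta_{\rho-1}\ll\delta_k$, it has exactly one, and
$$
|E^\rho-E^{\rho-1}|\le\beta_{\rho-1},\qquad\|\psi^\rho-\psi^{\rho-1}\|\le C\beta_{\rho-1}/\delta_k . \tag{11}
$$

For $\rho\ge100r_0$, apply Lemma 3 with $f=0$. Because of the gap, $\psi^\rho_{\rm in}$ is within $e^{-\gamma\rho/10}/\delta_k$ of its projection $\|\psi^\rho_{\rm in}\|^2\psi^\rho$. So $\psi^\rho$ has norm at most $2e^{-\gamma\rho/10}/\delta_k$ outside $\mathcal B(\sigma,\rho/2)$. A hop out of $\mathcal B(\sigma,\rho)$ either starts there or has $j>\rho/2$. This gives the required bound $\beta_\rho$.

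Summing (11) proves (R1) and (R2) with $\rho_0=1000r_0$. It also gives $\|\mathcal N^{1/2}\psi^\rho\|\le\frac14$, where $\mathcal N=\sum_j|\hat n_j-\sigma_j|$ is at most $\rho$ on $\mathcal B(\sigma,\rho)$.

We next bound the probability that the requirement first fails at step $\rho$. Move $h$ along $v_j=1-2\sigma_j$, $j\le\rho$. On the ball, $H-h\cdot\sigma$ changes by $y\mathcal N$. By (3), $E^{\rho-1}-h\cdot\sigma$ is $\frac18$-Lipschitz on the set of $y$ where it has been constructed. It also lies within $Cg$ of $e_\ell$.

After subtraction of $h\cdot\sigma$, each ordered eigenvalue of an operator in the list is nondecreasing in $y$. In a fixed small neighbourhood of $e_\ell$ its slope is at least $\frac12$. Indeed, $\mathcal N\ge1$ except on the states $|\ell',\sigma\rangle$ with $\ell'\ne\ell$, and these carry weight $O(g^2)$ there.

Each eigenvalue therefore excludes a set of $y$ of length at most $C\delta_k$. There are at most $d(r_k+2)e^{4\sqrt\rho}$ eigenvalues. By (4), the failure probability is at most $\delta_k^{1/2}$. The sum over $\rho$, together with the probability lost in Lemma 1, is below $p$ for large $r_0$.

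For (R3), exclude those $z$ for which $E^\rho\pm z$ is within $\delta_k$ of the spectrum of $H_{\mathcal B(\sigma,\rho)}$, or of the spectrum of a ball of radius at most $r_k$ inside it. This removes measure at most $\delta_k^{1/2}\le e^{-\sqrt\rho}$. For the remaining $z$ we have $\|w^\pm\|\le1/\delta_k$.

Replacing $\psi^\rho$ by $\psi^{\lfloor\rho/10\rfloor}$ in the source changes $w^\pm$ by at most $e^{-\gamma\rho/300}/\delta_k$. By Lemma 3, the modified vector has norm at most $e^{-\gamma\rho/10}/\delta_k^2$ outside $\mathcal B(\sigma,\rho/2)$. The sum of these two bounds is below $e^{-\nu\rho}$. ∎

The same observation about hops leaving the ball shows that, for $z\notin X^\rho$,
$$
\|(E^\rho+z-H)w^+-Y\psi^\rho\|+\|(E^\rho-z-H)w^--Y^\dagger\psi^\rho\|\le Ce^{-\nu\rho}. \tag{12}
$$

## 5 Spectral diffusion above the threshold

We now assume $2\alpha^2>1$ and (G). We fix $p$ small, and then $g$ small. Constants may from here on depend on both.

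Call $\sigma$ *regular up to $\rho$* if (R1)–(R3) hold for both $|a,\sigma\rangle$ and $|b,\sigma\rangle$ at all radii in $[\rho_0,\rho]$. Call it *regular* if this holds for every $\rho$. Each $\sigma$ is regular with probability at least $1-2p$.

A large enough ball is the whole Fock space. A regular $\sigma$ thus has exact eigenpairs $(E_\ell,\psi_\ell)$ of $H$ for $\ell=a,b$, and a transition frequency
$$
\omega(\sigma)=E_b-E_a=e_b-e_a+O(g).
$$

From now on $X^\rho$ is the union of the exceptional sets for $a$ and $b$. At radius $\rho$, define
$$
f^+_\ell=\langle Y\psi_\ell^\rho|w_\ell^+\rangle,\qquad f^-_\ell=\langle Y^\dagger\psi_\ell^\rho|w_\ell^-\rangle,\qquad\Phi_Y^\rho=(f_b^+-f_b^-)-(f_a^+-f_a^-).
$$
The operator $H_{\mathcal B(\sigma,\rho)}-h\cdot\sigma$ depends only on $h_i,\varepsilon_i,\sigma_i$ with $i\le\rho$. The same is then true of these functions, of $X^\rho$, and of regularity up to $\rho$.

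Choose $0<\kappa<\nu/2$ with $e^\kappa<2\alpha^2$, and a large constant $j_0>\rho_0$. Call spin $j$ *effective for $\sigma$* if $j\ge j_0$, $\sigma$ is regular up to $j-1$, and
$$
h_j\notin X^{j-1},\qquad|\Phi^{j-1}_{Y_j}(h_j)|\ge e^{-\kappa j}.
$$
This property depends on $\sigma$ only through $\sigma_1,\dots,\sigma_{j-1}$. It does not depend on $\varepsilon_j$.

### 5.1 An effective spin separates frequencies

**Lemma 5.** Let $\sigma,\sigma'$ first differ at $j$. For every $t>0$,
$$
\mathbb P\big(\sigma,\sigma'\text{ regular},\ j\text{ effective},\ |\omega(\sigma)-\omega(\sigma')|\le t\big)\le Ct\,e^{\kappa j}\alpha^{-2j}.
$$

*Proof.* Fix all variables except $\varepsilon_j$, with $j$ effective. Let $\varepsilon,\varepsilon'$ be two values of $\varepsilon_j$ at which both configurations are regular. We may take $\sigma_j=1$.

Fix $\ell\in\{a,b\}$. Let $(E,\psi)$ and $(E',\psi')$ be the eigenpairs attached to $|\ell,\sigma\rangle$ at these two values. Put $\Pi=|\hat n_j-\sigma_j|$. We first show that
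$$
\|\Pi\psi\|\le C\varepsilon\,e^{Cj^{3/5}}. \tag{13}
$$
Take $\rho=O(j)$ with $e^{-\nu\rho}\le\alpha^j$. Then $\|(H_{\mathcal B}-E^\rho)\Pi\psi^\rho\|=\|[H_{\mathcal B},\Pi]\psi^\rho\|\le\varepsilon$. By (R1), $\Pi\psi^\rho$ is within $\varepsilon e^{\rho^{3/5}}$ of $\|\Pi\psi^\rho\|^2\psi^\rho$. Since $\|\Pi\psi^\rho\|\le p$, this and (R2) give (13).

By (R2), both $\psi$ and $\psi'$ are within $Ce^{-\nu j}$ of the same vector $\xi=\psi^{j-1}$. Let $\tilde w=S_j^-w^+(h_j)$, computed at radius $j-1$ with $Y=Y_j$. Then $\Pi\tilde w=\tilde w$. By (12), (R2) and (R3),
$$
(E-H)\tilde w=V_j\xi+O(e^{-3\nu j/4}).
$$
We also have $\Pi(E-H)\Pi\psi=\varepsilon V_j(1-\Pi)\psi$. Together with (13), these identities give
$$
\langle V_j\xi|\Pi\psi\rangle=\varepsilon\langle\tilde w|V_j\xi\rangle+O(\varepsilon e^{-\nu j/2})=\varepsilon\big(f_\ell^+(h_j)+O(e^{-\nu j/2})\big).
$$
The same holds with primes, and $f^+_\ell(h_j)$ is real. Since $V_j$ exchanges the ranges of $\Pi$ and $1-\Pi$,
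$$
\langle\psi'|V_j|\psi\rangle=\langle V_j\xi|\Pi\psi\rangle+\langle\Pi\psi'|V_j\xi\rangle+O(\varepsilon e^{-\nu j/2}).
$$
Identity (3) now yields
$$
E-E'=(\varepsilon^2-\varepsilon'^2)\big(f_\ell^+(h_j)+O(e^{-\nu j/2})\big).
$$

For $\sigma'$, where $\sigma'_j=0$, the same computation with $\tilde w=S_j^+w^-(h_j)$ gives $f_\ell^-$ in place of $f^+_\ell$. The functions at radius $j-1$ are the same for $\sigma$ and $\sigma'$. Hence $\omega(\sigma)-\omega(\sigma')$ changes between the two coupling values by
$$
(\varepsilon^2-\varepsilon'^2)\big(\Phi^{j-1}_{Y_j}(h_j)+O(e^{-\nu j/2})\big).
$$
For $j_0$ large, the second factor has modulus at least $\frac12e^{-\kappa j}$. The event therefore confines $\varepsilon_j^2$ to a set of diameter at most $4te^{\kappa j}$. The density of $\varepsilon_j^2$ is at most $C\alpha^{-2j}$. ∎

### 5.2 Few spins are ineffective

Let $N(\sigma)$ be the number of $j\le L$ that are not effective for $\sigma$.

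**Lemma 6.** $\mathbb E[N(\sigma)\mathbf 1_{\sigma\text{ regular}}]\le C$, uniformly in $\sigma$ and $L$.

*Proof.* We first show that, whenever $\sigma$ is regular up to $\rho$,
$$
\int_I\ln^+\frac1{|\Phi_Y^\rho(z)|}\,dz\le C. \tag{14}
$$
By (G), there is $z_0$ in the upper half-plane at which no $\varphi_{Y,b}-\varphi_{Y,a}$ vanishes. By (R1), $\Phi^\rho_Y(z_0)$ tends to this value as $p,g\to0$, uniformly in $\rho$ and $L$. Thus $|\Phi^\rho_Y(z_0)|\ge c$.

The function $\Phi^\rho_Y$ is rational with real poles. Therefore $\ln|\Phi_Y^\rho(z_0)|$ is at most the Poisson integral of $\ln|\Phi_Y^\rho|$ over the real line. Each of its four terms is, up to a sign, the Stieltjes transform of a positive atomic measure of mass at most one. By Boole's identity, such a transform exceeds $s$ in modulus on a real set of measure at most $2/s$. Hence $\int_{\mathbb R}\ln^+|\Phi_Y^\rho|\le32$. The Poisson kernel is bounded above on $\mathbb R$ and below on $I$, so (14) follows.

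Next, insert (12) into the definition of $f_\ell^\pm$ at radius $\rho+1$, and use (R2) and (R3). If $\sigma$ is regular up to $\rho+1$, this gives
$$
|\Phi_Y^{\rho+1}(z)-\Phi_Y^\rho(z)|\le Ce^{-\nu\rho/2}\qquad\text{for }z\in I\setminus(X^\rho\cup X^{\rho+1}). \tag{15}
$$

Let $\rho^*\le L$ be the largest radius up to which $\sigma$ is regular. Put
$$
Z_j=X^{j-1}\cup\{z\in I:|\Phi_{Y_j}^{j-1}(z)|<e^{-\kappa j}\}.
$$
The field $h_j$ is independent of the variables of the first $j-1$ spins. The expectation in the lemma is thus at most $j_0+\mathbb E\sum_{j=j_0}^{\min(L,\rho^*+1)}|Z_j|$. By (15), for $j_0$ large,
$$
Z_j\subset\bigcup_{\rho=j-1}^{\rho^*}X^\rho\ \cup\ \bigcup_{Y\in\mathcal Y}\{z\in I:|\Phi_Y^{\rho^*}(z)|<2e^{-\kappa j}\}.
$$
The measures of the first sets are summable in $j$ by (R3). The second sets involve the same functions for every $j$, so their measures are summable by (14). ∎

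### 5.3 The frequencies fill a set of positive measure

**Lemma 7.** There is $c_1>0$ with the following property. For every $L$ and every $t\ge2^{-L}$, with probability at least $1-6p$, the $t$-neighbourhood of $\{\omega(\sigma):\sigma\text{ regular}\}$ has measure at least $c_1$.

*Proof.* Give each configuration mass $2^{-L}$. Pairs that first differ at $j$ then have total mass $2^{-j}$. Let $\Xi$ be the mass of pairs of regular configurations that first differ at an effective spin and whose frequencies are within $t$. By Lemma 5,
$$
\mathbb E\,\Xi\le Ct\sum_j\Big(\frac{e^\kappa}{2\alpha^2}\Big)^j\le Ct .
$$
The convergence of this series is where the threshold enters.

By Markov's inequality and Lemma 6, there is a constant $C_1$ such that the following all hold with probability at least $1-6p$:

- the regular configurations have mass at least $\frac12$;
- $2^{-L}\sum_{\sigma\text{ regular}}N(\sigma)\le C_1$;
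- $\Xi\le C_1t$.

The regular configurations with $N(\sigma)\le4C_1$ then have mass at least $\frac14$.

View configurations as paths in a binary tree. At each vertex where the next spin is not effective, keep only one of the two branches, chosen by a fair coin. A path survives with probability $2^{-N(\sigma)}$. Some outcome therefore leaves a set of regular configurations of mass at least $m_*=2^{-4C_1}/4$. Any two of them first differ at an effective spin.

Divide $\mathbb R$ into intervals of length $t$. Suppose that the frequencies of the surviving configurations occupy $D$ of them. The Cauchy–Schwarz inequality gives
$$
m_*^2\le D\,(\Xi+2^{-L})\le D\,(C_1+1)\,t .
$$
Thus $Dt\ge c_1:=m_*^2/(C_1+1)$. ∎

### 5.4 A resonant spin cannot be dressed

We can now prove Theorem 2. Assume also that $p\le c_*/4$, and choose $K$ with $(1-c_1)^K\le p$. Apply Lemma 7 to $H_n$ with $t=g\alpha^{n+K+\zeta}$, which exceeds $2^{-n}$ for large $n$.

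The resulting neighbourhood lies in $I$ and is independent of $h_{n+1},h_{n+2},\dots$. With probability at least $1-7p$, there are therefore $q\in(n,n+K]$ and a regular $\sigma\in\{0,1\}^n$ such that
$$
|h_q-\omega(\sigma)|\le t\le\varepsilon_q .
$$
For each $q$, take the lexicographically first such $\sigma$. It depends only on $H_n$ and $h_q$. By (R3), after discarding a further probability $2Kne^{-\sqrt n}$, all $h_i$ with $n<i\le2n$ and $i\ne q$ avoid the set $X^n$ of this configuration.

Fix $L\ge q$ and put $H'=H_L-\varepsilon_qV_q$. Extend the eigenvectors $\psi_a,\psi_b$ of $H_n$ by setting all further spins down. Dress them to first order:
$$
\chi_\ell=\psi_\ell+\sum_{\substack{n<i\le\min(2n,L)\\ i\ne q}}\varepsilon_iS_i^+w^-_\ell(h_i),
$$
where $w_\ell^-$ is computed at radius $n$ with $Y=Y_i$. We have
$$
(H'-E_\ell)\psi_\ell=\sum_{n<i\le L,\ i\ne q}\varepsilon_iS_i^+Y_i^\dagger\psi_\ell .
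$$
By (12), (R2) and (R3),
$$
(H'-E_\ell)S_i^+w_\ell^-(h_i)=-S_i^+Y_i^\dagger\psi_\ell+O(e^{-\nu n/2}).
$$
The first-order terms with $i\le2n$ cancel. Hence, as $n\to\infty$ and uniformly in $L$,
$$
\|(H'-E_\ell)\chi_\ell\|\le C(\alpha^ne^{-\nu n/2}+\alpha^{2n})=o(\varepsilon_q),\qquad\|\chi_\ell-\psi_\ell\|=o(1).
$$

Put $u=S_q^+\chi_a$ and $v=\chi_b$. Since $|E_a+h_q-E_b|\le\varepsilon_q$,
$$
\|(H_L-E_b)u\|\le(2+o(1))\varepsilon_q,\qquad\|(H_L-E_b)v\|\le(1+o(1))\varepsilon_q .
$$
On the other hand, by (R1),
$$
|\langle v|[H_L,\hat n_q]|u\rangle|=\varepsilon_q|\langle\chi_b|Y_q|\chi_a\rangle|\ge(4c_*-2p-o(1))\,\varepsilon_q .
$$
If $Q$ commutes with $H_L$, then $[H_L,\hat n_q]=[H_L-E_b,\hat n_q-Q]$. The same matrix element is therefore at most $(3+o(1))\varepsilon_q\|\hat n_q-Q\|$. It follows that $\|\hat n_q-Q\|\ge c_*$ for large $n$.

The total exceptional probability is at most $8p$, and we rename this number $p$. The last assertion of Theorem 2 follows from the inequality $\mathbb P(\limsup_n\mathcal A_n)\ge\limsup_n\mathbb P(\mathcal A_n)$, valid for any events $\mathcal A_n$. ∎

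## 6 Loss of LIOMs is not thermalization

Theorem 2 shows that distant spins change by a finite amount for suitable initial states. It does not say that typical states thermalize. At weak coupling they do not: by Proposition 4, most product states remain close to eigenstates. This agrees with the expectation that a weakly coupled grain may fail to start an avalanche [17].

What is lost at $1/\sqrt2$ is localization of the full spectrum. The value coincides with the avalanche prediction because both arguments compare the second-order scale $\alpha^{2j}$ with $2^{-j}$. In the avalanche argument the first scale is a decay rate. Here it is a frequency shift, and no ergodic bath is needed.

## 7 Conclusions

For a fixed, weakly coupled sun satisfying (G), a complete set of LIOMs exists for $\alpha<1/\sqrt2$ and fails to exist for $\alpha>1/\sqrt2$. At weak coupling, this extends the proven range of full localization from $1/8$ to its optimal value. It also gives a rigorous statement on the other side of the transition, for both Quantum Sun Hamiltonians discussed in [1].

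Our proofs require small $g$. They do not cover the coupling of order one used in simulations and in [10], the critical point itself, level statistics, or disordered spin chains. They do show that excluding avalanches is not enough to guarantee LIOMs, since spectral diffusion alone can destroy them.
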